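# Deciding Connectivity in Dynamic Streams Requires Ω(n log³ n) Bits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ahn, Guha and McGregor showed that the connectivity of an $n$-vertex graph, given as a stream of edge insertions and deletions, can be decided in one pass with $O(n\log^3 n)$ bits. The best known lower bound was $\Omega(n\log n)$. We prove that $\Omega(n\log^3 n)$ bits are necessary. The bound holds for arbitrary randomized algorithms with constant error, on streams whose graph is simple at all times. It also settles the space complexity of bipartiteness, $s$–$t$ connectivity, and $k$-edge-connectivity for constant $k$.

Our main tool is a localization lemma: on a random set of about $n/\sqrt S$ vertices, any $S$-bit summary of a random graph can be simulated by separate messages of $O(1+S/n)$ bits from the individual vertices. The lemma also gives a general transfer of lower bounds from distributed graph sketching to multigraph streams.

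## 1. Introduction

A *dynamic graph stream* starts from the empty graph on $n$ vertices. Each update inserts an absent edge or deletes a present one. An algorithm reads the stream once and answers a question about the final graph.

### Previous results

Ahn, Guha and McGregor [AGM12] compute a spanning forest, and hence decide connectivity and bipartiteness, in $O(n\log^3 n)$ bits. They use the $L_0$-sampler of Jowhari, Sağlam and Tardos [JST11]. They also decide $k$-edge-connectivity in $O(kn\log^3n)$ bits. The known lower bounds are as follows.

* Deciding connectivity needs $\Omega(n\log n)$ bits, even without deletions (Sun and Woodruff [SW15]). Zhang [Zha26] recently proved a multi-pass version.
* *Outputting a spanning forest* needs $\Omega(n\log^3 n)$ bits (Nelson and Yu [NY19], building on [JST11, KNP+17]). This was recently extended to all error probabilities and to bounded deletions [CCMW26, CHH+26]. These proofs use the edges that the algorithm outputs.
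* In *distributed sketching*, each vertex sees only its own neighborhood and sends one message to a referee. There, deciding connectivity needs $\Omega(\log^3 n)$ bits per vertex (Yu [Yu21]).

Yu noted that it was unclear whether his technique extends to streams. Sawettamalya and Yu [SY25, §4] list the optimality of $O(n\log^3n)$ for deciding connectivity in dynamic streams as an open problem, with $\Omega(n\log n)$ as the best lower bound.

### New results

**Theorem 1.** Any one-pass randomized algorithm for dynamic graph streams on $n$ vertices that solves either of the following problems with error at most $1/3$ uses $\Omega(n\log^3 n)$ bits.

1. Distinguish disconnected graphs from $\lceil n^{1/50}\rceil$-edge-connected graphs.
2. Decide whether a connected graph is bipartite.

This holds even if all insertions precede all deletions.

Thus connectivity and bipartiteness have space complexity $\Theta(n\log^3n)$. The proof gives the same result for $s$–$t$ connectivity. The lower bound also applies to deciding $k$-edge-connectivity for every $k\le n^{1/50}$, where it is tight for constant $k$. It applies as well to approximating the minimum cut within any multiplicative factor.

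Our second result concerns *multigraph streams*. In these, an update changes one edge multiplicity by $\pm1$, and multiplicities stay nonnegative.

**Theorem 2.** Let $\mathcal A$ be a randomized $S$-bit algorithm, $S\ge1$, for multigraph streams of length at most $n^4$ on $n$ vertices. Let $0<\varepsilon<1$ and $2\le m\le \varepsilon n/(16\sqrt S)$. There is a distributed sketching protocol on $m$ vertices such that, for every simple input graph $G_0$:

* each vertex sends $O(1+S/n)$ bits in expectation;
* the referee's output is within total variation distance $\varepsilon$ of $(\iota,\mathcal A(\tau))$.

Here $(\iota,\tau)$ is a random pair independent of the coins of $\mathcal A$, and $\iota:[m]\to[n]$ is an injection. The stream $\tau$ is valid and has length at most $n^4$. Its final graph is the disjoint union of $\iota(G_0)$ and a multigraph on the other vertices.

Distributed sketching lower bounds therefore transfer to multigraph streams whenever a solution for a disjoint union restricts to a solution for each part. Examples are connected components, spanning forests, maximal independent sets and spanners. Known simulations of turnstile algorithms, such as [LNW14], produce a global linear sketch. Theorem 2 instead produces a sketch that is local to vertices. Theorem 1 does not need multigraphs.

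### The approach

We start from the lower-bound idea of [JST11], which bounds the space of samplers through the universal relation and augmented indexing. A second player cancels a known prefix of the input, so the memory must pay separately for each successive piece. A random relabeling makes all coordinates interchangeable.

We apply this idea with the *vertices* of a random graph as the pieces. Reveal the neighborhoods in random order. Given a prefix, the memory holds about $S/n$ bits about the next neighborhood. The new observation is that this quantity increases by only $O(S/n^2)$ per step, on average. These increments control the dependence between different vertices.

As a result, given the memory and a prefix, the edges leaving a small vertex set can be sampled almost independently, one vertex at a time. A referee who holds these edges can delete them and continue running the algorithm. The rest of the graph stays in place and is never revealed in full.

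For Theorem 1 we combine this with a hard instance obtained by deleting edges from a uniformly random graph. The instance borrows two further ideas. Having many more "rows" than "columns" comes from [NY19]. Arranging blocks in a cycle that computes a parity comes from [Yu21].

## 2. Preliminaries

Logarithms are base 2. We write $\mathrm H$ for entropy, $\mathrm H_2$ for binary entropy, $D(\cdot\|\cdot)$ for relative entropy, and $\mathrm{unif}$ for a uniform distribution. "Distance" means total variation distance.

An $S$-bit algorithm has at most $2^S$ memory states and free access to a read-only random string. Its transition and output functions are arbitrary. We extend them to all states and updates.

In a *sketching protocol*, the input is a labeling of the pairs $\binom{[m]}2$ by a finite alphabet $\Sigma$. Graphs are the case $\Sigma=\{0,1\}$. Player $v$ sees the labels of the pairs containing $v$ and sends one message to a referee. All randomness is public. Messages are prefix-free, so the entropy of a message is at most its expected length.

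Besides standard information inequalities, we use two published results. The first is the rejection sampling lemma of Harsha, Jain, McAllester and Radhakrishnan.

**Fact A [HJMR10].** A sender and a receiver share randomness, and the sender alone knows a distribution $\kappa$ on a finite set. She can send a prefix-free message of expected length $O(1+D(\kappa\|\mathrm{unif}))$ from which the receiver produces a sample with law exactly $\kappa$.

The second concerns the decision version of the universal relation, $\mathrm{UR}_{\rm dec}(U)$. Alice has $I\subseteq[U]$. Bob has $J\subsetneq I$ and a partition $(Q_0,Q_1)$ of $[U]\setminus J$. They are promised that $I\setminus J\subseteq Q_i$ for some $i$. Alice sends one message, and Bob must output $i$.

**Fact B [Yu21, §3].** A public-coin one-way protocol for $\mathrm{UR}_{\rm dec}(U)$ with error at most $1/U$ on every valid input has worst-case message length $\Omega(\log^3U)$.

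## 3. The localization lemma

Let $X$ be a uniformly random labeling of $\binom{[n]}2$ by $\Sigma$. Let $f$ be any function of $X$ with at most $2^S$ values. Let $\iota:[m]\to[n]$ be an independent uniformly random injection.

Write $G$ for the induced labeling, $G_{uv}=X_{\iota(u)\iota(v)}$. Write $\partial$ for the labels of the pairs with exactly one endpoint in $\iota([m])$. We call
$$\Phi=(\iota,f(X),\partial)$$
the *snapshot*.

**Lemma 3 (localization).** Let $2\le m\le n/2$. There is a sketching protocol on $m$ vertices with the following properties when its input $\tilde G$ is uniformly random.

* Each player sends $O(1+S/n)$ bits in expectation. The constant is absolute.
* The referee outputs $\tilde\Phi$ such that $(\tilde G,\tilde\Phi)$ is within distance $8m\sqrt S/n$ of $(G,\Phi)$.

**Proof.** Put $\gamma=m\sqrt S/n$. We may assume $\gamma\le1/8$, since otherwise the claim is trivial.

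*Step 1: the chain rule over vertices.* Let $\sigma$ be a uniform permutation of $[n]$, independent of $X$. Put $Y_{ij}=X_{\sigma(i)\sigma(j)}$ and $W=(\sigma,f(X))$. For disjoint sets of pairs $F,F'$, define the *deficiency*
$$d(F\mid F')=|F|\log|\Sigma|-\mathrm H(Y_F\mid Y_{F'},W).$$
It has four properties.

* (a) It is nonnegative, and nondecreasing in $F'$.
* (b) For disjoint sets, $d(F_1\cup F_2\mid F')=d(F_1\mid F')+d(F_2\mid F'\cup F_1)$.
* (c) It is unchanged if one permutation $\pi$ of $[n]$ is applied to both $F$ and $F'$. Indeed, $\sigma\pi$ is also uniform and independent of $X$, and it carries the same information as $\sigma$.
* (d) $d(\binom{[n]}2\mid\emptyset)\le S$, because $Y$ is uniform given $\sigma$ and $\mathrm H(f(X))\le S$.

Let $E_t$ be the set of pairs that meet $[t]$. Let $a_t=d(E_{t+1}\setminus E_t\mid E_t)$. Then
$$a_t\ge0,\qquad \sum_{t=0}^{n-1}a_t\le S. \tag{1}$$

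*Step 2: comparison with a product distribution.* Let $h=\lfloor n/2\rfloor$, and fix $0\le t<h$ for now. Take $\iota(v)=\sigma(t+v)$, and define
$$P=(t,W,Y_{E_t}),\qquad G_v=(G_{uv})_{u\ne v},\qquad Z_v=(Y_{t+v,j})_{j>t+m}.$$
Write $Z=(Z_1,\dots,Z_m)$. The snapshot $\Phi$ is a function of $(P,Z)$.

Together, $G_v$ and $Z_v$ are the labels of the star from $t+v$ to the other vertices outside $[t]$. This star has $n-t-1\ge n/2$ pairs. By (c), its deficiency given $E_t$ is $a_t$.

Let $\alpha_t$ be the deficiency, given $E_t$, of the $m-1$ pairs of $G_v$. By (c), it does not depend on $v$. Reveal the star one pair at a time, starting with the pairs of $G_v$. By (a) and (c), the successive deficiencies are nondecreasing. Therefore
$$\alpha_t\le\frac{m-1}{n-t-1}\,a_t\le\frac{2m}{n}\,a_t. \tag{2}$$

Let $\mu$ be the law of $(P,G,Z)$, and define
$$\nu(p,g,z)=\mu(p)\,\mathrm{unif}(g)\prod_{v=1}^m\mu(z_v\mid p,g_v).$$
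Undefined conditional laws are taken to be uniform. The variables $G$ and $Z$ are exactly the labels of $E_{t+m}\setminus E_t$. So (b) gives
$$\mathbb E_\mu\log\frac{\mu(g,z\mid p)}{\mathrm{unif}(g,z)}=\sum_{i=0}^{m-1}a_{t+i},
\qquad
\mathbb E_\mu\log\frac{\mu(z_v\mid p,g_v)}{\mathrm{unif}(z_v)}=a_t-\alpha_t. \tag{3}$$
Subtracting the second identity, for each $v$, from the first yields
$$D(\mu\|\nu)=\sum_{i=0}^{m-1}(a_{t+i}-a_t)+m\alpha_t. \tag{4}$$

*Step 3: a random prefix length.* Now choose $t$ independently of $(X,\sigma)$, with
$$\Pr[t=j]=\theta_j=\frac{2(h-j)}{h(h+1)}\qquad(0\le j<h).$$
Set $\theta_j=0$ for other integers $j$. From here on, $\mu$ and $\nu$ include the randomness of $t$. The injection $\iota$ is still uniform and independent of $X$.

We have $\theta_j\le4/n$. So (1) and (2) give
$$\mathbb E\,a_t\le 4S/n,\qquad m\,\mathbb E\,\alpha_t\le8\gamma^2. \tag{5}$$
Also, $\theta_{j-i}-\theta_j\le 2i/(h(h+1))$ for all $j$ and all $i\ge0$. Hence
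$$\mathbb E\sum_{i=0}^{m-1}(a_{t+i}-a_t)=\sum_{i=0}^{m-1}\sum_j a_j(\theta_{j-i}-\theta_j)\le\frac{m(m-1)S}{h(h+1)}\le\frac{4m(m-1)S}{n^2-1}\le4\gamma^2.$$
Since $t$ is part of $P$, averaging (4) gives $D(\mu\|\nu)\le12\gamma^2$. By Pinsker's inequality, $\mu$ and $\nu$ are within distance $3\gamma$.

*Step 4: the protocol.* Sample $p$ publicly from its marginal under $\mu$. Player $v$ sees $g_v$ and computes
$$\rho_v=\frac{\mu(g_v\mid p)}{\mathrm{unif}(g_v)}.$$
If $\rho_v\ge1/2$, she lets $\kappa_v$ be the law $\mu(z_v\mid p,g_v)$. Otherwise she lets $\kappa_v$ be uniform. Using Fact A, she conveys a sample $z_v\sim\kappa_v$ to the referee. Different players use independent shared randomness. The referee outputs the snapshot determined by $(p,z)$.

To bound the cost, note that $\mathrm{unif}(g_v)\le2\mu(g_v\mid p)$ when $\rho_v\ge1/2$, and $D(\kappa_v\|\mathrm{unif})=0$ otherwise. On a uniform input, (3) and (5) therefore give
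$$\mathbb E\,D(\kappa_v\|\mathrm{unif})\le2\,\mathbb E(a_t-\alpha_t)\le 8S/n.$$
So each message has expected length $O(1+S/n)$.

To bound the distance, let $\varphi(\rho)=\rho\ln\rho-\rho+1$. This function is nonnegative, and it exceeds $0.15$ on $[0,1/2]$. On a uniform input, $\mathbb E\,\varphi(\rho_v)=(\ln2)\,\mathbb E\,\alpha_t$. Hence $\Pr[\rho_v<1/2]\le5\,\mathbb E\,\alpha_t$.

By (5), the probability that some player has $\rho_v<1/2$ is at most $40\gamma^2$. Outside this event the protocol samples $z$ exactly as $\nu$ does. The law of $(p,g,z)$ in the protocol is therefore within distance $3\gamma+40\gamma^2\le8\gamma$ of $\mu$. ∎

Conditioning on a random prefix to obtain near-independence is reminiscent of correlation rounding [RT12]. Inequality (2) is a form of Han's inequality.

## 4. Proof of Theorem 2

Let $q=n^2$ and $\Sigma=\{0,\dots,q-1\}$. Draw the coins of $\mathcal A$ publicly. For each value of the coins, let $f(X)$ be the memory state after inserting $X_e$ copies of every pair $e$, in a fixed order.

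The players publicly draw a uniform labeling $B$ of $\binom{[m]}2$. They run the protocol of Lemma 3 on
$$\tilde G=(G_0+B)\bmod q.$$
This input is uniform for every $G_0$, and each player can compute her part of it. So each message has expected length $O(1+S/n)$.

The referee resumes $\mathcal A$ from the state in the snapshot. He deletes all copies of the edges with exactly one endpoint in $\iota([m])$, whose multiplicities are in the snapshot. He then deletes $B_{uv}$ copies of each edge $\iota(u)\iota(v)$. He outputs $\iota$ and the answer of $\mathcal A$.

Fix $G_0$ and the coins. Since $B=(\tilde G-G_0)\bmod q$, the output is a function of $(\tilde G,\tilde\Phi)$. Replacing this pair by the true pair $(G,\Phi)$ changes the law of the output by at most $8m\sqrt S/n\le\varepsilon/2$.

In the true experiment, all labels of $G$ are nonzero except with probability at most $\binom m2/q\le\varepsilon/2$. When they are all nonzero, $B=G-G_0$ over the integers. The insertions and deletions then form a valid stream $\tau$ of length at most $n^4$, with the required final graph. In the exceptional event, let $\tau$ simply insert $\iota(G_0)$. The pair $(\iota,\tau)$ is independent of the coins, and the total distance is at most $\varepsilon$. ∎

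## 5. A hard problem for one vertex

The masking in Section 4 needs large multiplicities. For simple graphs, we instead obtain the hard instance by deleting edges from uniformly random neighborhoods.

Let $U$ be large and put $w=U^8$. Given a set $x\subseteq[w]$ and a coloring $\chi:[w]\to\{0,1\}$, the **row experiment** is as follows.

1. Choose $c\in\{0,1\}$ and $\ell\in[U]$ uniformly and independently.
2. Choose a uniform subset $A\subseteq x\cap\chi^{-1}(c)$ of size $\min\{\ell U,\ |x\cap\chi^{-1}(c)|\}$.
3. Put $T=x\setminus A$.

In the application, $x$ is a neighborhood, $T$ is deleted and $A$ survives.

**Lemma 4.** Let $x$ and $\chi$ be uniform and independent, and let $M$ be a function of $x$. If $\mathrm H(c\mid M,\chi,T)\le U^{-3}$, then $\mathrm H(M)=\Omega(\log^3U)$.

**Proof.** We construct a protocol for $\mathrm{UR}_{\rm dec}(U)$. As in [JST11], we duplicate coordinates and permute them randomly.

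*A large family with a good decoder.* Since $\min(p,1-p)\le\mathrm H_2(p)$, the best predictor of $c$ from $(M,\chi,T)$ errs with probability at most $U^{-3}$.

Partition the sets $x$ into classes by the value of $(M,|x|)$. This pair has entropy at most $\eta:=\mathrm H(M)+\log(w+1)$. Consider the class of a random $x$.

* By Markov's inequality, its probability is below $2^{-4\eta}$ with probability at most $1/4$.
* Likewise, the predictor's conditional error on it exceeds $4U^{-3}$ with probability at most $1/4$.
* The size $|x|$ lies outside $[w/3,2w/3]$ with probability $o(1)$.

So there are $r\in[w/3,2w/3]$, a family $\mathcal F\subseteq\binom{[w]}r$ with $|\mathcal F|\ge2^{-4\eta}\binom wr$, and a decoder $\hat c(\chi,T)$ with error at most $4U^{-3}$ when $x$ is uniform in $\mathcal F$.

Let $\mathcal D_\ell$ denote the row experiment with $x$ uniform in $\mathcal F$, with $\chi$ uniform, and with $\ell$ fixed. For every $\ell\in[U]$, the decoder errs with probability at most $4U^{-2}$ under $\mathcal D_\ell$.

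*The protocol.* Let the inputs be $I$ and $(J,Q_0,Q_1)$, with correct answer $i^*$. Replace each element of $[U]$ by $U$ copies, and identify the copies with $[U^2]\subseteq[w]$. For a set $L\subseteq[U]$, let $L'$ be the set of its copies.

Alice sends $|I|$. Both players then know the padding set $\Delta=\{U^2+1,\dots,U^2+r-U|I|\}$. Put
$$x^*=I'\cup \Delta,\qquad T^*=J'\cup \Delta,\qquad A^*=I'\setminus J'.$$
Then $|x^*|=r$, and $|A^*|=\ell U$ for $\ell=|I\setminus J|\in[U]$.

Bob draws a uniform bit $e$. He colors $Q_i'$ with $i\oplus e$ for $i=0,1$, and colors all other elements of $[w]$ by independent fair bits. Call this coloring $\chi^*$. All of $A^*$ has color $c=i^*\oplus e$, which is a uniform bit.

The public randomness contains $\lceil U2^{4\eta}\rceil$ independent uniform permutations of $[w]$. Alice sends the index of the first one, $\pi$, with $\pi(x^*)\in\mathcal F$. There is none with probability at most $e^{-U}$, and she then sends an arbitrary index. Bob outputs
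$$\hat c\big(\chi^*\circ\pi^{-1},\ \pi(T^*)\big)\oplus e.$$
The message has $4\eta+O(\log U)=4\mathrm H(M)+O(\log U)$ bits.

*Correctness.* Condition on Alice finding $\pi$. Put $x=\pi(x^*)$, $\chi=\chi^*\circ\pi^{-1}$ and $A=\pi(A^*)$. We compare the law of $(x,c,\chi,A)$ with $\mathcal D_\ell$.

In both, $x$ is uniform in $\mathcal F$. In both, the law of $(c,\chi,A)$ given $x$ is invariant under the permutations of $[w]$ that preserve $x$. Let $k_1$ and $k_2$ count the elements of color 1 inside and outside $x$. Given $(x,c,k_1,k_2)$, the possible pairs $(\chi,A)$ form a single orbit of these permutations. Both laws are uniform on that orbit. It therefore suffices to compare the laws of $(c,k_1,k_2)$ given $x$.

The bit $c$ is uniform in both experiments. Under $\mathcal D_\ell$, given $c$, the counts are independent sums of $r$ and $w-r$ fair bits. In the protocol the same holds, except that at most $U^2$ of the bits are fixed. Each sum still contains at least $w/4$ fair bits.

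The distance between $\mathrm{Bin}(j,1/2)$ and its shift by one equals its largest point mass, which is at most $1/\sqrt j$. Replacing the fixed bits by fair bits, one at a time, thus changes the law by at most $U^2\cdot2/\sqrt w=2U^{-2}$.

On every valid input, the protocol therefore errs with probability at most $e^{-U}+4U^{-2}+2U^{-2}\le1/U$. Fact B gives $4\mathrm H(M)+O(\log U)=\Omega(\log^3U)$. ∎

## 6. Proof of Theorem 1

The *double cover* of a graph has vertices $v^+$ and $v^-$ for each vertex $v$. It has edges $u^+v^-$ and $v^+u^-$ for each edge $uv$. It is always bipartite. The double cover of a connected graph is connected if and only if the graph is not bipartite.

In the problem $\mathrm{GapBip}_\lambda$, the final graph is promised to be $\lambda$-edge-connected. It is also promised either to be bipartite, or to remain non-bipartite after the removal of any set of fewer than $\lambda$ edges. The task is to decide which case holds.

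**Proposition 5.** Let $n'$ be large, and put $n=\lfloor n'/3\rfloor$ and $U=\lfloor n^{1/40}\rfloor$. Solving $\mathrm{GapBip}_U$ on $n'$ vertices with error at most $1/3$ requires $\Omega(n\log^3 n)$ bits, even if all insertions precede all deletions.

Let $\mathcal A$ be such an algorithm with $S$ bits. We may assume $S\le n\log^3n$. Set
$$K=U^4,\qquad w=U^8,\qquad N=U^{12},\qquad m=K(N+w).$$
Then $m\le2n^{2/5}$, so $m\sqrt S/n=o(1)$.

### 6.1 The hard stream

Partition $[m]$ into $K$ blocks, indexed by $b\in\mathbb Z_K$. Each block consists of $N$ *rows* and $w$ *columns*. Identify the columns of each block with $[w]$.

Let $X$ be a uniformly random graph on $[n]$, and let $\iota$ and $G$ be as in Section 3. For a row $u$, let $x_u\subseteq[w]$ be the set of its $G$-neighbors among the columns of its own block. Let $G^\circ$ consist of the labels of $G$ on all pairs other than row–column pairs within a block.

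Independently for each block $b$, choose a uniform coloring $\chi_b$ of its columns and a uniform *query row* $u_b$. Independently for each row $u$ of block $b$, run the row experiment on $(x_u,\chi_b)$ to obtain $(c_u,A_u,T_u)$.

The stream has the following vertices:

* $v^+$ and $v^-$ for each $v\in[n]$;
* disjoint *hub* sets $B_{b,0}$ and $B_{b,1}$, each of size $U$, for each block $b$;
* *spare* vertices, which bring the total to $n'$.

A row $u$ is represented by $\iota(u)^+$, and a column $j$ by $\iota(j)^-$. All other vertices $v^\pm$ are called *unused*. The stream has three phases, each performed in a fixed order.

**Phase 1.** Insert the double cover of $X$.

**Phase 2.** Insert the following edges. Each touches a hub vertex, so none is already present.

* For each $b$, insert all edges between $B_{b,0}$ and $B_{b,1}$.
* Join each column $j$ of block $b$ to all of $B_{b,\chi_b(j)}$.
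* Join each unused vertex $v^+$ to all of $B_{0,0}$. Join each unused vertex $v^-$, and each spare vertex, to all of $B_{0,1}$.
* Join each query row $u_b$ to all of $B_{b+1,1}$. Call these $U$ edges the $b$-th *link*.

**Phase 3.** Delete every Phase 1 edge that touches a row or a column, except the edges from each row $u$ to the columns $A_u$ of its own block.

This is a valid stream of simple graphs. Each $|x_u\cap\chi_b^{-1}(c_u)|$ has law $\mathrm{Bin}(w,1/4)$. So with probability $1-me^{-\Omega(w)}=1-o(1)$, every row has $|A_u|\ge U$.

**Claim 6.** Suppose $|A_u|\ge U$ for every row $u$. Then the final graph satisfies the promise of $\mathrm{GapBip}_U$. It is bipartite if and only if $\bigoplus_b c_{u_b}=0$.

**Proof.** Without the links, the graph splits into parts $\Gamma_b$. The part $\Gamma_b$ contains the hubs, columns and rows of block $b$. The part $\Gamma_0$ also contains the unused and spare vertices.

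Each part can be built from the complete bipartite graph on its hubs by adding vertices one at a time, each with at least $U$ edges to earlier vertices. So each part is $U$-edge-connected.

Each part is also bipartite. Its two proper 2-colorings are indexed by a bit $z_b$:

* $B_{b,i}$ gets $z_b\oplus i$;
* a column $j$ gets $z_b\oplus\chi_b(j)\oplus1$;
* a row $u$ gets $z_b\oplus c_u$;
* unused vertices $v^+$ get $z_0\oplus1$, while unused vertices $v^-$ and spare vertices get $z_0$.

An edge of the $b$-th link is properly colored if and only if $z_{b+1}=z_b\oplus c_{u_b}$. These $K$ equations have a solution if and only if $\bigoplus_bc_{u_b}=0$.

After the removal of fewer than $U$ edges, every part is still connected and every link still has an edge. So the graph is still connected, and the same criterion decides whether it is bipartite. ∎

Consequently, $\mathcal A$ computes $\bigoplus_bc_{u_b}$ with error at most $1/3+o(1)$.

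### 6.2 Localizing the algorithm

For each value of the coins of $\mathcal A$, let $f(X)$ be the memory state after Phase 1. The updates of Phases 2 and 3 are determined by $\iota$, $\partial$ and the *side information*
$$G^\circ,\qquad(\chi_b,u_b)_b,\qquad(T_u)_u.$$
Indeed, each deleted edge comes from a pair recorded in $\partial$, a pair recorded in $G^\circ$, or an element of some $T_u$. So the answer of $\mathcal A$ is a function of its coins, the snapshot $\Phi$ and the side information.

The side information and the bits $c_u$ are generated from $G$ using fresh randomness. We may therefore replace $(G,\Phi)$ by the pair produced by Lemma 3, at a cost of $o(1)$ in error. We obtain a sketching protocol on a uniform graph, still called $G$, with these properties.

* Each player's expected message length is at most some $\beta=O(1+S/n)$.
* Given the messages and the side information, the referee computes $\bigoplus_bc_{u_b}$ with error at most $0.34$.

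We now fix the public randomness, including the coins of $\mathcal A$, and we fix $G^\circ$. These are independent of the sets $x_u$ and of the random choices within blocks. By Markov's inequality, the following three conditions fail with probabilities at most $0.85$, $0.05$ and $0.05$, respectively. So some fixing satisfies all of them.

* The error is at most $0.4$.
* The row messages have total expected length at most $20KN\beta$.
* The column messages have total expected length at most $20Kw\beta$.

After this fixing, the message $M_u$ of a row is a function of $x_u$ alone. The message of a column depends only on the sets $x_u$ in its block. Different blocks are therefore independent.

### 6.3 From the parity to one block

For block $b$, let $C_b$ be the tuple of its column messages, and put
$$R_b=\big(\chi_b,\ (M_u,T_u)_{u\text{ a row of block }b}\big),\qquad V_b=(R_b,C_b,u_b).$$
The referee's answer is a function of $(V_b)_b$.

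Let $\epsilon_b\le1/2$ be the least error with which $c_{u_b}$ can be predicted from $V_b$. Then
$$1-2\epsilon_b=\mathbb E\,\big|\mathbb E[(-1)^{c_{u_b}}\mid V_b]\big|.$$
The pairs $(V_b,c_{u_b})$ are independent, and the referee's error is at most $0.4$. Hence
$$0.2\le\mathbb E\,\Big|\mathbb E\Big[\prod_b(-1)^{c_{u_b}}\ \Big|\ (V_b)_b\Big]\Big|=\prod_b(1-2\epsilon_b)\le e^{-2\sum_b\epsilon_b}.$$
It follows that $\sum_b\epsilon_b<1$.

By Markov's inequality, each of the next three conditions fails for at most a quarter of the blocks. So some block $b$ satisfies all of them:
$$\epsilon_b\le4/K,\qquad \sum_{u}\mathrm H(M_u)\le80N\beta,\qquad \mathrm H(C_b)\le80w\beta. \tag{6}$$
Here and below, $u$ ranges over the rows of this block.

### 6.4 From one block to one row

Let $\mathbf c=(c_u)_u$. The query row is uniform and independent of $(\mathbf c,R_b,C_b)$. Fano's inequality gives
$$\frac1N\sum_u\mathrm H(c_u\mid R_b,C_b)=\mathrm H(c_{u_b}\mid V_b)\le\mathrm H_2(4/K).$$
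Given $\chi_b$, the triples $(c_u,M_u,T_u)$ are independent. Therefore
$$\sum_u\mathrm H(c_u\mid M_u,\chi_b,T_u)=\mathrm H(\mathbf c\mid R_b)\le\mathrm H(C_b)+\mathrm H(\mathbf c\mid R_b,C_b)\le80w\beta+N\,\mathrm H_2(4/K).$$

Since $S\le n\log^3n$, we have $\beta=O(\log^3U)$. The average term on the left is thus at most
$$80\beta U^{-4}+\mathrm H_2(4U^{-4})=o(U^{-3}).$$
So all but an $o(1)$ fraction of the rows satisfy $\mathrm H(c_u\mid M_u,\chi_b,T_u)\le U^{-3}$. By (6), at least half of the rows satisfy $\mathrm H(M_u)\le160\beta$.

Apply Lemma 4 to a row with both properties. It gives $\beta=\Omega(\log^3U)=\Omega(\log^3n)$. Since $\beta=O(1+S/n)$, we conclude that $S=\Omega(n\log^3n)$. This proves Proposition 5, and with it part 2 of Theorem 1.

### 6.5 Connectivity

Following [AGM12], turn a stream for $\mathrm{GapBip}_U$ into a stream for its double cover by replacing each update with the two corresponding updates. Insertions still precede deletions.

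If the final graph is bipartite, its double cover is disconnected. Moreover, the two copies of any fixed vertex lie in different components.

Otherwise, remove fewer than $U$ edges from the double cover. They project to fewer than $U$ edges of the original graph. Removing those edges leaves a connected non-bipartite graph. The double cover of that graph is connected, spans all vertices, and avoids the removed edges. So the full double cover is $U$-edge-connected.

To obtain an odd number of vertices, add a twin of one vertex, which receives a copy of every update at that vertex. This preserves both cases. Finally, $U\ge\lceil(2n'+1)^{1/50}\rceil$ for large $n'$.

Part 1 of Theorem 1 now follows from Proposition 5. Taking $s$ and $t$ to be the two copies of a fixed vertex gives the same lower bound for $s$–$t$ connectivity. ∎

## References

[AGM12] K. J. Ahn, S. Guha, A. McGregor. Analyzing graph structure via linear measurements. SODA 2012.

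[CCMW26] Z. Chao, J. Cen, H. Ma, H. Wang. Space-optimal algorithms for spanning forests in dynamic streams at every confidence level: with and without deletion constraints. arXiv:2611.04365, 2026.

[CHH+26] T.-M. Cheung, Y. Hsiang, S.-E. Huang, P.-T. Lin, M.-T. Tsai. Space-optimal spanning tree algorithms in bounded-deletion streams. arXiv:2611.41602, 2026.

[HJMR10] P. Harsha, R. Jain, D. McAllester, J. Radhakrishnan. The communication complexity of correlation. IEEE Transactions on Information Theory 56(1), 2010.

[JST11] H. Jowhari, M. Sağlam, G. Tardos. Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems. PODS 2011. arXiv:1012.4889.

[KNP+17] M. Kapralov, J. Nelson, J. Pachocki, Z. Wang, D. P. Woodruff, M. Yahyazadeh. Optimal lower bounds for universal relation, and for samplers and finding duplicates in streams. FOCS 2017.

[LNW14] Y. Li, H. L. Nguyen, D. P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. STOC 2014.

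[NY19] J. Nelson, H. Yu. Optimal lower bounds for distributed and streaming spanning forest computation. SODA 2019. arXiv:1807.05135.

[RT12] P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.

[SW15] X. Sun, D. P. Woodruff. Tight bounds for graph problems in insertion streams. APPROX/RANDOM 2015.

[SY25] P. Sawettamalya, H. Yu. A (very) nearly optimal sketch for $k$-edge connectivity certificates. arXiv:2510.16336, 2025.

[Yu21] H. Yu. Tight distributed sketching lower bound for connectivity. SODA 2021. arXiv:2007.12323.

[Zha26] Z. Zhang. Settling nondeterministic communication complexity of graph connectivity. arXiv:2610.32346, 2026.
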